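\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Rc}{\mathcal R}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Algebraic entropy can be $\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a realization theorem for the algebraic entropy of birational maps of projective space. Let $V$ be an integer polynomial in power series whose coefficients are printed by counter machines, with $V(0)=1$. If $V$ has a unique zero $q$ of least modulus, and $q$ is positive and simple, then $\log(1/q)$ is the algebraic entropy of a birational map, over any field. Theta series are of this kind, and it follows that $\pi$, and more generally $\pi\sqrt\alpha$ for every positive rational $\alpha$, is an algebraic entropy. The same construction yields a birational map whose degree sequence is a geometric progression plus a bounded aperiodic sequence. This degree sequence satisfies no piecewise linear recurrence with real coefficients, which answers a question of Hasselblatt and Propp.
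\end{abstract}
\maketitle

\section{Introduction}

\subsection{Algebraic entropy}
The dynamical degree of a dominant rational self-map $f$ of projective space is $\lambda(f)=\lim_n\deg(f^n)^{1/n}$, and $\log\lambda(f)$ is its algebraic entropy. Which numbers arise in this way? Bellon and Viallet \cite{BV} expected $\lambda(f)$ always to be an algebraic integer, and Hasselblatt and Propp \cite{HP} put this conjecture at the center of their study of degree-growth. It was disproved by Bell, Diller and Jonsson \cite{BDJ}, and for birational maps by the same authors with Krieger \cite{BDJK}.

In those papers the map comes first. Its dynamical degree is the solution of a power series equation, and Diophantine approximation shows that the solution is transcendental. Here we go in the other direction: we start from a number and build a map. We call a birational self-map of a projective space a \emph{Cremona map}.

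\begin{theorem}\label{Tpi}
Over any field there is a Cremona map whose algebraic entropy is exactly $\pi$. More generally, $\pi\sqrt\alpha$ is the algebraic entropy of a Cremona map for every rational $\alpha>0$.
\end{theorem}

Thus Gelfond's constant $e^\pi$ and Ramanujan's constant $e^{\pi\sqrt{163}}$ are dynamical degrees. All the numbers $e^{\pi\sqrt\alpha}$ are transcendental, by the Gelfond--Schneider theorem. To our knowledge, no transcendental value of $\lambda(f)$ had been identified with a classical constant before.

\subsection{A realization theorem}
Theorem~\ref{Tpi} is a special case of a general result. A counter machine is a finite automaton with finitely many counters, which it can raise, lower and test for zero. If such a machine prints one integer per step, we call the generating function of its output a \emph{counter series} (Definition~\ref{Dmachine}). Polynomials with integer coefficients are counter series, and so is $\sum z^{m^2}$. Let $\Rc\subset\Z[[z]]$ be the ring generated by all counter series. Its elements are holomorphic in the unit disk.

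\begin{theorem}\label{Tmain}
Let $V\in\Rc$ with $V(0)=1$. Suppose that $q\in(0,1)$ is a simple zero of $V$ and that $V$ has no other zero with $|z|\le q$. Then over any field there is a Cremona map $f$ with $\lambda(f)=1/q$.
\end{theorem}

The components of $f$ are Laurent polynomials with integer coefficients, and the same formula works over every field. The dimension depends on $V$ and is very large.

When $V$ is a polynomial, the numbers $1/q$ that occur are the Perron numbers greater than $1$. So Theorem~\ref{Tmain} is a transcendental counterpart of Lind's theorem \cite{L} that their logarithms are entropies of mixing shifts of finite type.

The proof has three steps. In Section~\ref{Smachines} we make a polynomial map run a counter machine, with the counters stored as orders of vanishing. In Section~\ref{Sentropy} we insert this map into an invertible recurrence in which each singularity starts a new run. The outputs of the runs control how many singularities appear later, and this gives an exact equation for the dynamical degree. In Section~\ref{Srealize} we connect the runs to one another so that the equation becomes $V=0$.

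\subsection{Degree sequences}
Hasselblatt and Propp showed that $\deg(f^n)$ need not satisfy a linear recurrence, and asked whether it must satisfy a piecewise linear one \cite[Question 9.8]{HP}. The first step of our construction is enough to settle this (Section~\ref{SPL}).

\begin{theorem}\label{TPL}
There are a Cremona map $f$ and integers $a,\sigma\ge2$ such that, for $n\ge1$,
\[
\deg(f^n)=\begin{cases}a\sigma^n+2&\text{if $n$ is a square,}\\ a\sigma^n+1&\text{otherwise.}\end{cases}
\]
This sequence satisfies no piecewise linear recurrence with real coefficients, even for large $n$.
\end{theorem}

\section{Definitions}

\subsection{Degree}
We work over an arbitrary field $\Bbbk$ and write self-maps of $\PP^d$ in affine coordinates. For an irreducible hypersurface $E\subset\PP^d$, let $\ord_E$ be the order of vanishing along $E$. The order of a vector of functions is the least order of its entries. We use two standard formulas:
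\begin{equation}\label{Edeg}
\sum_E\deg(E)\ord_E\varphi=0,\qquad
\deg f=\sum_E\deg(E)\max(0,-\ord_Ef).
\end{equation}
Here $\varphi$ is a nonzero rational function, $f=(f_1,\dots,f_d)$ is a rational map, and the sums include the hyperplane at infinity.

\begin{lemma}\label{Lroot}
If $f$ is a Cremona map and $k\ge1$, then $\lambda(f)^{1/k}$ is the dynamical degree of a Cremona map.
\end{lemma}
\begin{proof}
Let $F(x_1,\dots,x_k)=(x_2,\dots,x_k,f(x_1))$ on $(\A^d)^k$. Then $F^k=f\times\dots\times f$, so \eqref{Edeg} gives $\deg f^n\le\deg F^{kn}\le k\deg f^n$.
\end{proof}

\subsection{Counter machines}
\begin{definition}\label{Dmachine}
A \emph{machine with $r$ counters} has a finite set $S$ of states. To each $s\in S$ and each $Z\subseteq\{1,\dots,r\}$ it assigns a next state $s'(s,Z)$ and an increment $\eta(s,Z)\in\{-1,0,1\}^r$, with $\eta_a(s,Z)\ge0$ for $a\in Z$.

A \emph{configuration} is a pair $(s,\gamma)\in S\times\Z_{\ge0}^r$. Its successor is $(s'(s,Z),\gamma+\eta(s,Z))$, where $Z=\{a:\gamma_a=0\}$. The \emph{run} from $s_0$ is the sequence of configurations, numbered from $0$, that starts at $(s_0,0)$.

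If $s_0,s_1,\dots$ are the states of a run and $\varphi\colon S\to\Z$ is any function, we say that the run \emph{prints} the sequence $u(n)=\varphi(s_n)$. We call $u$ a \emph{counter sequence} and $\sum_{n\ge0}u(n)z^n$ a \emph{counter series}.
\end{definition}

Counter sequences are bounded. Any finite collection of them is printed by a single run, since machines can be run side by side. In what follows the number of states is irrelevant, but the number of counters matters. Part (b) of the next lemma is the usual compression of counters; compare \cite{FMR}.

\begin{lemma}\label{Lspeed}
Suppose that one run with $r$ counters prints $u_1,\dots,u_m$.
\begin{enumerate}
\item[(a)] For each $N\ge0$, one run with $r$ counters prints all the sequences $n\mapsto u_a(N+n)$.
\item[(b)] For each $k\ge1$, one run with $r$ counters prints all the sequences $n\mapsto u_a(kn+i)$ with $0\le i<k$.
\end{enumerate}
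\end{lemma}
\begin{proof}
(a) Keep the contents of the counters at time $N$ as a reserve, recorded in the state. Take decrements from the reserve for as long as it lasts, and treat a counter as zero when both it and its reserve are zero.

(b) Write the value of each counter as $k\gamma+\rho$, where $0\le\rho<2k$, and $\rho\ge k$ if $\gamma>0$. The new machine keeps $\gamma$ in a counter, and keeps $\rho$ and the old state in its state. The next $k$ zero tests have the same outcomes for the initial value $\rho$ as for $k\gamma+\rho$. So the new state determines the next $k$ steps of the old machine, which we apply to $\rho$. Afterwards $0\le\rho<3k$. If $\rho\ge2k$, replace $(\gamma,\rho)$ by $(\gamma+1,\rho-k)$. If $\rho<k$ and $\gamma>0$, replace it by $(\gamma-1,\rho+k)$. All this is one step of the new machine.
\end{proof}

By part (b), every $V\in\Rc$ can be written as
\begin{equation}\label{Esection}
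V(z)=\sum_{i=0}^{k-1}z^iV^{(i)}(z^k),\qquad V^{(i)}\in\Rc.
\end{equation}

\section{Existing literature}

\subsection{Values of dynamical degrees}
The dynamical degree is an algebraic integer for birational maps of surfaces \cite{DF}, for polynomial maps of the plane \cite{FJ}, and for monomial maps \cite{HP}. Conversely, Blanc and van Santen \cite{BvS} realized every weak Perron number by a polynomial automorphism. Their result contains the case of Theorem~\ref{Tmain} in which $V$ is a polynomial.

The closest antecedents of this paper are \cite{BDJ} and \cite{BDJK}. There a monomial map with matrix $A$ is composed with an involution, and the dynamical degree satisfies $\sum_j\Psi(A^j)\lambda^{-j}=1$ for a fixed piecewise linear function $\Psi$. We take from these papers the idea that an aperiodic orbit of a contracted hypersurface can appear in such an equation. Their examples have dimensions two and three, the least possible. What we gain in higher dimension is the freedom to choose the equation.

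On the finer behavior of degree sequences, Hu \cite{Hu} proved that $\deg(f^n)/\lambda(f)^n$ is bounded by a polynomial in $n$, which answers \cite[Question 9.5]{HP}.

\subsection{Singularity patterns and machines}
We compute degrees by listing the singularity patterns of a recurrence and then balancing zeros against poles. This is Halburd's method \cite{Ha}. It was applied to unconfined patterns in \cite{RGWMS}; see also \cite{T}. Our recurrence \eqref{Erec} is a vector-valued relative, with delays, of the Hietarinta--Viallet equation \cite{HV}. Simulating counter machines by polynomial iteration is a familiar way to prove undecidability; a recent instance, which works with the sizes of the coordinates, is \cite{Pos}.

\section{Examples}\label{Sexamples}
In this section we deduce Theorem~\ref{Tpi} from Theorem~\ref{Tmain}. The facts about modular functions that we use are classical; see \cite{BB} for theta functions and \cite[\S\S11--13]{Cox} for the $j$-function.

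\begin{example}[Theta series]
Consider a machine with two counters that works in phases. At the start of phase $m=0,1,2,\dots$, one counter holds $m$ and the other is empty. The machine empties the first into the second, spending two steps on each unit. In one more step it detects that the first counter is zero and adds $1$ to the second. The counters then exchange roles.

Phase $m$ takes $2m+1$ steps, so it starts at time $m^2$. The state can record both the start of a phase and the parity of $m$. With one more idle step per phase, phase $m$ starts at time $m(m+1)$. Hence $\Rc$ contains
\[
\theta(z)=1+2\sum_{m\ge1}z^{m^2},\qquad\theta(-z),\qquad\psi(z)=\sum_{m\ge0}z^{m(m+1)}.
\]
\end{example}

\begin{example}[Entropy $\pi$]
Let
\[
V(z)=2\theta(-z)^4-\theta(z)^4=1-24z+24z^2-96z^3+\cdots.
\]
Put $z=e^{\pi i\tau}$. The function $\theta$ has no zeros in the disk. The modular function $1-\theta(-z)^4/\theta(z)^4$ is an unramified covering of $\C\setminus\{0,1\}$ by the upper half-plane. Its fibers are the orbits of $\Gamma(2)$, and its value at $\tau=i$ is $1/2$. So the zeros of $V$ are simple and come from the orbit of $i$.

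The points of this orbit have imaginary parts $1/(c^2+d^2)$, where $(c,d)$ is the bottom row of the matrix, so that $c$ is even and $d$ is odd. The largest value is $1$, and it occurs only for $\tau\in i+2\Z$. Thus Theorem~\ref{Tmain} applies with $q=e^{-\pi}$.
\end{example}

\begin{example}[Complex multiplication]
The Eisenstein series $E_4=1+240z+\cdots$ and the discriminant $\Delta=z-24z^2+\cdots$ satisfy
\begin{align*}
E_4(z^2)&=\theta(z)^8-\theta(z)^4\theta(-z)^4+\theta(-z)^8,\\
\Delta(z^2)&=z^2\bigl(\theta(z)\theta(-z)\psi(z)\bigr)^8.
\end{align*}
By \eqref{Esection} with $k=2$, they belong to $\Rc$. Now put $z=e^{2\pi i\tau}$, so that $j(\tau)=E_4^3/\Delta$.

Let $n\ge2$, and let $H$ be the class polynomial of discriminant $-4n$. It is monic, with integer coefficients and simple roots. These roots are the numbers $j(\tau)$ with $\tau=(-b+2i\sqrt n)/(2a)$, where $ax^2+bxy+cy^2$ is a primitive positive form of discriminant $-4n$. Then
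\[
V=\Delta^{\deg H}\,H(E_4^3/\Delta)
\]
lies in $\Rc$, has constant term $1$, and vanishes exactly at these points $\tau$. Their imaginary parts are $\sqrt n/a$. Since $b$ is even, $a=1$ forces $\tau\in i\sqrt n+\Z$. Moreover $j'(i\sqrt n)\ne0$. So Theorem~\ref{Tmain} gives a Cremona map of entropy $2\pi\sqrt n$.

For $\alpha=u/v$ with $u,v$ positive integers, take $n=4uv$ and apply Lemma~\ref{Lroot} with $k=4v$. The entropy becomes $\pi\sqrt\alpha$, which proves Theorem~\ref{Tpi}.
\end{example}

\begin{example}[Ratios of periods]
Let $j_0>1728$ be an integer, and write $j_0=j(iy)$ with $y>1$. The same argument applies to $V=E_4^3-j_0\Delta$ and gives entropy $2\pi y$.
\end{example}

\section{Machines as polynomial maps}\label{Smachines}
Fix a machine with $r$ counters, an integer $g\ge2$, and finitely many functions $\varphi_l\colon S\to\Z$ with $|\varphi_l|\le g$. Put
\begin{equation}\label{Esigma}
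\sigma=(r+2)(2g+1).
\end{equation}
Let $L$ be a field with a discrete valuation $\ord$, and fix $\varpi\in L$ of order $1$. We write $a\sim b$ if $\ord(a/b-1)>0$.

\subsection{One step}
We use a vector of variables $x=(t,\bar t,(c_a)_{a\le r},(b_s)_{s\in S},(o_l)_l)$. A value of $x$ with entries in $L$ \emph{encodes} the configuration $(s,\gamma)$ if
\[
t\sim\varpi,\quad\bar t\sim\varpi^{-1},\quad c_a\sim\varpi^{\gamma_a},\quad o_l\sim\varpi^{-\varphi_l(s)},\quad b_s\sim1,
\]
and all the other entries $b_{s^*}$ have positive order.

Write $t^{[e]}$ for $t^e$ if $e\ge0$, and for $\bar t^{\,-e}$ if $e<0$. Put
\[
A_{s,Z}=\Bigl(b_s\prod_{a\in Z}c_a\prod_{a\notin Z}(1-c_a)\Bigr)^{2g+1}.
\]
Let $G$ be the polynomial map that fixes $t$ and $\bar t$ and acts on the other variables by
\begin{gather*}
c_a\mapsto c_a\sum_{s,Z}A_{s,Z}\,t^{[\eta_a(s,Z)]},\qquad
b_{s^*}\mapsto\sum_{s'(s,Z)=s^*}A_{s,Z},\\
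o_l\mapsto\sum_{s,Z}A_{s,Z}\,t^{[-\varphi_l(s'(s,Z))]}.
\end{gather*}
Its degree is at most $(r+1)(2g+1)+g\le\sigma$, however many states there are.

\begin{lemma}\label{Lstep}
If $x$ encodes a configuration, then $G(x)$ encodes its successor.
\end{lemma}
\begin{proof}
The residue of $c_a$ is $1$ if $\gamma_a=0$, and $0$ otherwise. So $A_{s,Z}\sim1$ when $s$ is the current state and $Z$ is the current set of empty counters. Every other $A_{s,Z}$ has order at least $2g+1$. The terms containing these others therefore have order at least $g+1$ in each sum, while the term containing the current pair has order at most $g$.
\end{proof}

\subsection{Stability}
The map $G$ need not be invertible. We homogenize it so that the terms which we later add to make it invertible are too small to affect the run.

Let $X$ be a vector with one more entry than $x$. Define the homogeneous polynomial map $\widehat G$ of degree $\sigma$ by
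\[
\widehat G\bigl(W\cdot(1,x)\bigr)=W^\sigma\cdot(1,G(x)).
\]
The entry of $X$ in the position of $o_l$ is denoted by $y_l$.

Fix an integer $\varepsilon\ge4g$ and a run with states $s_0,s_1,\dots$. For a variable $w$, let $x(w)$ have the entries $t=w$, $\bar t=w^{-1}$, $c_a=1$, $b_{s_0}=1$, $b_s=0$ for $s\ne s_0$, and $o_l=w^{-\varphi_l(s_0)}$. Put
\begin{equation}\label{ER}
R(w)=w^{-\varepsilon}\cdot(1,x(w)).
\end{equation}
The entries of $R(w)$ are polynomials in $1/w$.

Call a vector $X$ over $L$ \emph{$j$-good} if $X=W\cdot(1,x)$, where $\ord W=-\varepsilon\sigma^j$ and $x$ encodes configuration number $j$ of the run. In that case
\begin{equation}\label{Egood}
\ord X\ge-\varepsilon\sigma^j-g,\qquad\ord y_l=-\varepsilon\sigma^j-\varphi_l(s_j)<0.
\end{equation}

\begin{lemma}\label{Lgood}
\textup{(a)} If $\ord Y\ge0$, then $R(\varpi)+Y$ is $0$-good.

\textup{(b)} If $X$ is $j$-good and $\ord Y\ge-\varepsilon\sigma^j-g$, then $\widehat G(X)+Y$ is $(j+1)$-good.
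\end{lemma}
\begin{proof}
Put $n=0$ in (a) and $n=j+1$ in (b). Divide the vector by $\varpi^{-\varepsilon}$ in (a), and by $W^\sigma$ in (b). The result is $(1,x)+Y'$, where $x$ encodes configuration number $n$; in (b) this is Lemma~\ref{Lstep}. In (a) we have $\ord Y'\ge\varepsilon$, and in (b)
\[
\ord Y'\ge(\sigma-1)\varepsilon\sigma^j-g\ge3g(j+1).
\]
So $\ord Y'>\max(g,n)$ in both cases. The counters at time $n$ are at most $n$, so every entry of $x$ that is subject to a condition $\sim$ has order at most $\max(g,n)$. Hence the encoding survives the addition of $Y'$, and also the division by the new first entry, which is $\sim1$.
\end{proof}

\section{Algebraic entropy}\label{Sentropy}

\subsection{The map of a network}
\begin{definition}
Fix $r\ge0$ and $g\ge2$. A \emph{network} is a finite nonempty set $I$ of nodes, with the following data.
\begin{itemize}
\item Each node $i$ has an integer \emph{delay} $N_i\ge0$ and an integer \emph{weight} $\varepsilon_i\ge4g$.
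\item Each node $i$ sends to each node $l$ a \emph{signal} $U_{li}=\sum_{j\ge0}u_{li}(j)z^{j+1}$, possibly zero, with $|u_{li}(j)|\le g$.
\end{itemize}
We require that, for each $i$, one run with $r$ counters prints all the sequences $u_{li}$, $l\in I$.
\end{definition}

Given a network, take the disjoint union of the state sets of these machines. This is one machine with $r$ counters. It has a run for each node $i$, and functions $\varphi_l$ bounded by $g$ such that $\varphi_l$ prints $u_{li}$ along the run of $i$. Let $\sigma$ and $\widehat G$ be as in Section~\ref{Smachines}, and let $R_i$ be the vector \eqref{ER} for the run of $i$ and $\varepsilon=\varepsilon_i$. With $N=\max_iN_i$, consider the recurrence
\begin{equation}\label{Erec}
X_{n+1}=\widehat G(X_n)+\sum_{i\in I}R_i(y_{i,n-N_i})+X_{n-N-1}\qquad(n\ge0).
\end{equation}
Here $y_{i,m}$ is the entry $y_i$ of $X_m$, and the entries of $X_{-N-1},\dots,X_0$ are the coordinates on an affine space $\A^d$. The \emph{map of the network} is
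\[
f\colon(X_{-N-1},\dots,X_0)\mapsto(X_{-N},\dots,X_1),
\]
so that $f^n=(X_{n-N-1},\dots,X_n)$.

We can solve \eqref{Erec} for $X_{n-N-1}$. Hence $f$ restricts to an open immersion on the set $\Omega\subset\A^d$ where the coordinates $y_{i,-N_i}$ are all nonzero. In particular $f$ is a Cremona map.

\subsection{Singularity patterns}
Let $E\subset\A^d$ be an irreducible hypersurface. If the orbit of its generic point stays in $\Omega$, then all $X_m$ are regular along $E$, and $\ord_Ey_{l,m}=0$ for all $l$ and all $m\ge-N_l$.

Otherwise, let $n\ge0$ be the first time at which the orbit lies outside $\Omega$. Then $f^n$ is an open immersion near the generic point of $E$. So it carries this point to a point of codimension one outside $\Omega$, that is, to the generic point of exactly one hyperplane $y_{i,-N_i}=0$. We say that $E$ has \emph{type} $(i,n)$.

\begin{lemma}\label{Lpattern}
Let $E$ have type $(i,n)$.
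\begin{enumerate}
\item[(a)] For $m\le n$, the vector $X_m$ is regular along $E$. For $-N_l\le m\le n$, the order of $y_{l,m}$ is $1$ if $(l,m)=(i,n-N_i)$, and $0$ otherwise.
\item[(b)] For $j\ge0$, the vector $X_{n+1+j}$ is $j$-good for the run and weight of $i$, with respect to $\ord_E$ and $\varpi=y_{i,n-N_i}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Regularity, and the assertion about orders when $m+N_l<n$, follow from the minimality of $n$. If $n-N_l\le m\le n$, then $y_{l,m}$ is a component of $f^n$. Its order along $E$ is thus the order of a coordinate function along the hyperplane $y_{i,-N_i}=0$.

(b) By (a), $X_{n+1}-R_i(\varpi)$ is regular, so $X_{n+1}$ is $0$-good by Lemma~\ref{Lgood}(a). Suppose that the assertion holds up to $j$. Then $X_{n+2+j}=\widehat G(X_{n+1+j})+Y$, where
\[
Y=\sum_lR_l(y_{l,n+1+j-N_l})+X_{n+j-N}.
\]
The arguments of the $R_l$ have order at most $0$, by (a) and \eqref{Egood}. Since $R_l(w)$ is polynomial in $1/w$, these terms are regular. The last term is regular or $j'$-good for some $j'<j$. Hence $\ord_EY\ge-\varepsilon_i\sigma^j-g$, and Lemma~\ref{Lgood}(b) applies.
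\end{proof}

\begin{lemma}\label{Linfty}
Along the hyperplane at infinity, $X_m$ and each $y_{l,m}$ have a pole of order exactly $\sigma^{\max(0,m)}$.
\end{lemma}
\begin{proof}
This is clear for $m\le0$. For $m\ge0$, the entry $y_l$ of the iterate $\widehat G^m$ is a nonzero homogeneous polynomial of degree $\sigma^m$. Indeed, $\widehat G^m(R_i(\varpi))$ is $m$-good over $\Bbbk(\varpi)$, by Lemma~\ref{Lgood} with $Y=0$.

It therefore suffices to show that $X_m-\widehat G^m(X_0)$ has order greater than $-\sigma^m$. Suppose that this holds up to $m=n$. In \eqref{Erec} the arguments of the $R_i$ then have poles, so these terms are regular, and the last term has order at least $-\sigma^n$. As $\widehat G$ is homogeneous of degree $\sigma$, the assertion follows for $m=n+1$.
\end{proof}

\subsection{The dynamical degree}
\begin{proposition}\label{Pnetwork}
Let $f$ be the map of a network, and let $0<q<1/\sigma$. Suppose that there are series $\delta_l\in\Z[[z]]$, convergent at $q$ with $|\delta_l(q)|<1$, such that at $z=q$
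\begin{gather}
\delta_l=\sum_iU_{li}\,z^{N_i}(1+\delta_i)\qquad(l\in I),\label{Edelta}\\
\sum_i\varepsilon_iz^{N_i+1}(1+\delta_i)=1-\sigma z.\label{Ebalance}
\end{gather}
Then $\lambda(f)=1/q$.
\end{proposition}
\begin{proof}
Let $h_i(n)$ be the total degree of the hypersurfaces of type $(i,n)$, with $h_i(n)=0$ for $n<0$. By Lemma~\ref{Lpattern} and \eqref{Egood}, the zeros of $y_{l,n-N_l}$ are exactly the hypersurfaces of type $(l,n)$, and they are simple. Its poles in $\A^d$ are the hypersurfaces of type $(i,n-N_l-1-j)$ with $j\ge0$, and there the pole has order $\varepsilon_i\sigma^j+u_{li}(j)$. So \eqref{Edeg} and Lemma~\ref{Linfty} give
\[
h_l(n)=\sigma^{\max(0,n-N_l)}+\sum_i\sum_{j\ge0}\bigl(\varepsilon_i\sigma^j+u_{li}(j)\bigr)h_i(n-N_l-1-j)
\]
for $n\ge0$. For the vector $h(z)$ of generating functions this reads $h=a+Kh$, where
\[
a_l(z)=\sum_{n\ge0}\sigma^{\max(0,n-N_l)}z^n,\qquad
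K_{li}(z)=z^{N_l}\Bigl(\frac{\varepsilon_iz}{1-\sigma z}+U_{li}(z)\Bigr).
\]
These series have nonnegative coefficients, and $K(0)=0$. Hence $h=\sum_{m\ge0}K^ma$.

Put $\xi_l=q^{N_l}(1+\delta_l(q))>0$. Equations \eqref{Edelta} and \eqref{Ebalance} give $K(q)\xi=\xi$. Choose $c,C>0$ with $c\xi\le a(q)\le C\xi$. Then $K(q)^ma(q)\ge c\xi$ for every $m$, so $h$ diverges at $q$. For $0<z<q$ we have $K(z)\le(z/q)K(q)$, and so $h(z)\le C\sum_m(z/q)^m\xi<\infty$. Thus each $h_l$ has radius of convergence $q$.

The function $y_{l,n-N_l}$ is a component of $f^n$. By \eqref{Edeg}, \eqref{Egood} and the two preceding lemmas,
\[
h_l(n)\le\deg f^n\le\sigma^n+\sum_i\sum_{j\ge0}(\varepsilon_i\sigma^j+g)\,h_i(n-1-j).
\]
Since $q<1/\sigma$, the series $\sum\deg(f^n)z^n$ also has radius of convergence $q$.
\end{proof}

\section{Prescribing the entropy}\label{Srealize}

\subsection{A large linear term}
We first treat series $V$ whose linear term outweighs the later ones.

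\begin{proposition}\label{Pdesign}
Let $U_1,\dots,U_m$ be counter series printed by one run with $r$ counters, with coefficients bounded by an integer $g\ge2$. Let $\sigma$ be given by \eqref{Esigma}. Suppose that $V=1-\sum_{n\ge1}v_nz^n$ lies in $\Z[z,U_1,\dots,U_m]$ and that
\begin{equation}\label{Edominant}
v_1\ge\sigma+16g+1+\sum_{n\ge2}|v_n|g^{1-n}.
\end{equation}
If $V(q)=0$ with $0<q<1/\sigma$, then the map of some network has dynamical degree $1/q$.
\end{proposition}
\begin{proof}
In our network a node receives signals only from nodes created before it, and all signals that are not mentioned are zero. So \eqref{Edelta} defines the series $\delta_l$ one after another. Call $\varepsilon_iz^{N_i+1}(1+\delta_i)$ the \emph{contribution} of node $i$. We shall make the contributions add up to $1-\sigma z-V$, which gives \eqref{Ebalance} at $q$.

\emph{Step 1: separating the tails.}
For a large integer $M$, write $U_a=P_a+z^{2M}T_a$, where $P_a$ consists of the terms of degree at most $2M$. Then $T_a(0)=0$. By Lemma~\ref{Lspeed}(a), a node may send any collection of signals of the form $\pm T_a$.

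Substituting into a fixed polynomial expression for $V$, we write $1-\sigma z-V$ as the sum of a polynomial $P\in\Z[z]$ and finitely many terms
\begin{equation}\label{Eterm}
c\,z^nT_{a_1}\cdots T_{a_p},\qquad c\in\Z\setminus\{0\},\quad p\ge1,\quad n\ge2Mp.
\end{equation}
The absolute values of the numbers $c$ and of the coefficients of $P$ add up to $O(M^C)$, for some $C$ independent of $M$.

\emph{Step 2: the products.}
Create a node $*$ with delay $M$ and weight $4g$ that receives nothing, so that $\delta_*=0$. For each term \eqref{Eterm}, create a new chain of nodes $i_1,\dots,i_p$. The nodes $i_1,\dots,i_{p-1}$ have delay $M$ and weight $4g$. Node $i_1$ receives $T_{a_1}$ from $*$. For $e\ge2$, node $i_e$ receives $T_{a_e}$ from $i_{e-1}$ and $-T_{a_e}$ from $*$. By \eqref{Edelta},
\[
\delta_{i_e}=z^{Me}T_{a_1}\cdots T_{a_e}.
\]
Add a twin $i_p'$ that receives the negatives of the signals received by $i_p$. Give $i_p$ and $i'_p$ the delay $n-Mp-1$, and the weights $4g+\max(c,0)$ and $4g+\max(-c,0)$ respectively. Together they contribute
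\[
(8g+|c|)z^{n-Mp}+c\,z^nT_{a_1}\cdots T_{a_p}.
\]

The nodes created so far thus contribute all the terms \eqref{Eterm}, plus a polynomial $P'$. This polynomial is divisible by $z^M$, and its coefficients are nonnegative with sum $O(M^C)$. It remains to supply the polynomial $P-P'=\sum_{n=1}^Db_nz^n$. We have $b_1=v_1-\sigma$ and $b_n=v_n$ for $2\le n<M$, while $\sum_{n\ge M}|b_n|g^{1-n}=O(M^Cg^{-M})$. So by \eqref{Edominant} we can fix $M$ such that
\begin{equation}\label{Eb}
b_1\ge16g+\sum_{n\ge2}|b_n|g^{1-n}.
\end{equation}

\emph{Step 3: the polynomial.}
Create a node $\circ$ with delay $0$ that receives nothing; we choose its weight last. Put $\beta_D=b_D$. For $n=D,D-1,\dots,2$ in turn, put $e_n=4g+\lceil|\beta_n|/g\rceil$ and $\beta_{n-1}=b_{n-1}-e_n$, and create two nodes:
\begin{itemize}
\item one with delay $n-2$ and weight $e_n$, which receives $-gz$ from $\circ$;
\item one with delay $n-1$ and weight $\beta_n+ge_n\ge4g$, which receives nothing.
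\end{itemize}
The first has $\delta=-gz$, so the two contribute $\beta_nz^n+e_nz^{n-1}$. Finally give $\circ$ the weight $\beta_1$. The contributions in this step then add up to $\sum b_nz^n$.

The weight $\beta_1$ is allowed. Indeed, $|\beta_{n-1}-b_{n-1}|\le|\beta_n|/g+4g+1$, so by induction and \eqref{Eb},
\[
\beta_1\ge b_1-\sum_{n\ge2}|b_n|g^{1-n}-2(4g+1)\ge4g.
\]

Since $q<1/(4g+2)$, we have $gq<1$ and $|T_a(q)|\le gq/(1-q)<1$. So $|\delta_l(q)|<1$ for every node, and Proposition~\ref{Pnetwork} applies.
\end{proof}

\subsection{The general case}
We now raise the zeros of $V$ to a high power. This makes the linear term large and does not change the number of counters.

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Write $V$ as an integer polynomial in counter series $U_a=\sum u_a(n)z^n$, all printed by one run with $r$ counters. For $k\ge1$, define $V_k$ by
\[
V_k(z^k)=\prod_{\zeta^k=1}V(\zeta z).
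\]
This is the determinant of multiplication by $V$ on the free $\Z[[z^k]]$-module with basis $1,z,\dots,z^{k-1}$. So $V_k(w)$ is an integer polynomial in $w$ and the series $V^{(i)}(w)$ of \eqref{Esection}, and hence in $w$ and the series $\sum_nu_a(kn+i)w^n$. By Lemma~\ref{Lspeed}(b), the latter are printed by one run with $r$ counters. Their coefficients are bounded independently of $k$.

Put $\lambda=1/q$. Choose $1<\mu<\nu<\lambda$ such that $q$ is the only zero of $V$ with $|z|\le1/\mu$. Then
\[
V(z)=(1-\lambda z)\exp\sum_{n\ge1}a_nz^n,\qquad a_n=O(\mu^n),
\]
and therefore
\[
V_k(w)=(1-\lambda^kw)\exp\Bigl(k\sum_{n\ge1}a_{kn}w^n\Bigr).
\]
On the circle $|w|=\nu^{-k}$, the argument of the exponential is $O(k(\mu/\nu)^k)$, which tends to $0$. By Cauchy's estimate, for large $k$ the exponential equals $1+\sum_{n\ge1}c_nw^n$ with $|c_n|\le\nu^{kn}$. Writing $V_k=1-\sum v_nw^n$, we get
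\[
v_1\ge\lambda^k-\nu^k,\qquad|v_n|\le2\lambda^k\nu^{k(n-1)}\quad(n\ge2).
\]

Take $g=\lceil10\nu^k\rceil$. Then $\sum_{n\ge2}|v_n|g^{1-n}\le\frac29\lambda^k$. Because $r$ does not depend on $k$, both $g$ and $\sigma$ are $O(\nu^k)=o(\lambda^k)$. So for large $k$, the number $g$ bounds the sequences $u_a$, inequality \eqref{Edominant} holds, and $q^k<1/\sigma$. Proposition~\ref{Pdesign}, applied to $V_k$ and its zero $q^k$, gives a Cremona map of dynamical degree $\lambda^k$. Lemma~\ref{Lroot} completes the proof.
\end{proof}

\section{Piecewise linear recurrences}\label{SPL}
If the machine is started only once, its output can be read directly from the degrees.

\begin{proposition}\label{Pexact}
Let $u$ be a counter sequence with $u(n)\ge1$ for all $n$. There are a Cremona map $f$ and integers $a,\sigma\ge2$ with $\deg f^n=a\sigma^n+u(n)$ for all $n\ge1$.
\end{proposition}
\begin{proof}
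Choose $g\ge2$ bounding $u$, and put $\varepsilon=4g$. Form $\widehat G$ and $R$ as in Section~\ref{Smachines}, with a single function $\varphi$ that prints $u$. Let $f=H^{-1}\circ F\circ H$, where
\[
F(w,X,Y)=(w,\widehat G(X)+Y,X),\qquad H(w,X,Y)=(w,X+R(w),Y).
\]
Then $f^n=(w,X_n-R(w),X_{n-1})$, where $X_{-1}=Y$, $X_0=X+R(w)$ and $X_{n+1}=\widehat G(X_n)+X_{n-1}$. Poles occur only along $w=0$ and at infinity.

Along $w=0$, the vector $X_n$ is $n$-good by Lemma~\ref{Lgood}. Since $u(n)\ge1$, its pole has order exactly $\varepsilon\sigma^n+u(n)$. For $n\ge1$, the poles of $R(w)$ and $X_{n-1}$ have order at most $\varepsilon\sigma^{n-1}+g$, which is smaller. At infinity $R(w)$ is regular, and $f^n$ has a pole of order $\sigma^n$, as in Lemma~\ref{Linfty}. Now \eqref{Edeg} gives the result with $a=\varepsilon+1$.
\end{proof}

We call $\Phi\colon\R^k\to\R$ \emph{piecewise linear} if there are finitely many real affine functions such that $\Phi$ is affine on each set where their signs ($+$, $0$ or $-$) are constant. Continuity is not required. This covers every expression built from affine functions, sums, $\max$ and $\min$.

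\begin{proof}[Proof of Theorem~\ref{TPL}]
Let $u(n)$ be $2$ if $n$ is a square and $1$ otherwise. It is a counter sequence by Section~\ref{Sexamples}, so Proposition~\ref{Pexact} gives a Cremona map with degrees $d_n=a\sigma^n+u(n)$.

Suppose that $d_{n+k}=\Phi(d_n,\dots,d_{n+k-1})$ for large $n$, with $\Phi$ piecewise linear. The argument of $\Phi$ is $a\sigma^n\mathbf e+\mathbf u_n$, where $\mathbf e=(1,\sigma,\dots,\sigma^{k-1})$ and $\mathbf u_n=(u(n),\dots,u(n+k-1))$. For each $\mathbf u\in\{1,2\}^k$, an affine function has constant sign at the points $a\sigma^n\mathbf e+\mathbf u$ once $n$ is large. So there are real numbers $A(\mathbf u)$ and $B(\mathbf u)$ with
\[
u(n+k)=A(\mathbf u_n)\sigma^n+B(\mathbf u_n)
\]
for large $n$. Since $u$ is bounded, $A(\mathbf u)=0$ for each $\mathbf u$ that occurs infinitely often. Hence $\mathbf u_n$ determines $\mathbf u_{n+1}$ for large $n$, and $u$ is eventually periodic. But the set of squares is not.
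\end{proof}

\begin{remark}
Recurrences with \emph{algebraic} coefficients can already be excluded by means of \cite{BDJ}. The degrees of that map are asymptotic to $C\lambda^n$ by \cite{BFJ}, and a piecewise linear recurrence with algebraic coefficients would force $\lambda$ to be algebraic. Theorem~\ref{TPL} allows arbitrary real coefficients, and its map is birational with an integer dynamical degree.
\end{remark}

\section{Comments and open questions}
Theorem~\ref{Tmain} is a sufficient condition, and we do not claim that it describes all algebraic entropies. The hypothesis $V(0)=1$ is essential to the proof. It excludes $V=2-3z$, for instance.

\begin{question}
Can $\lambda(f)$ be algebraic without being an algebraic integer? Can it be $3/2$?
\end{question}

We reach $e^\pi$ because $e^{-\pi}$ is a zero of a modular form. We know of no such description of $1/e$.

\begin{question}
Can an algebraic entropy be a nonzero rational number?
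\end{question}

A Cremona map with entropy $\pi$ must have dimension at least three, by \cite{DF}. We have made no attempt to keep the dimension small.

\begin{question}
What is the least dimension of a Cremona map with algebraic entropy $\pi$?
\end{question}

Finally, running a machine as in Section~\ref{Smachines} costs exponential degree-growth. So our method says nothing about maps of zero entropy, and in particular nothing about whether polynomially bounded degrees must grow like an integer power of $n$ \cite[Question 9.6]{HP}.

\begin{thebibliography}{RGWMS}

\bibitem[BDJ]{BDJ} J. P. Bell, J. Diller and M. Jonsson, \emph{A transcendental dynamical degree}, Acta Math. 225 (2020), 193--225.

\bibitem[BDJK]{BDJK} J. P. Bell, J. Diller, M. Jonsson and H. Krieger, \emph{Birational maps with transcendental dynamical degree}, Proc. London Math. Soc. 128 (2024); arXiv:2107.04113.

\bibitem[BV]{BV} M. P. Bellon and C.-M. Viallet, \emph{Algebraic entropy}, Comm. Math. Phys. 204 (1999), 425--437.

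\bibitem[BvS]{BvS} J. Blanc and I. van Santen, \emph{Dynamical degrees of affine-triangular automorphisms of affine spaces}, Ergodic Theory Dynam. Systems 42 (2022), 3551--3592.

\bibitem[BB]{BB} J. M. Borwein and P. B. Borwein, \emph{Pi and the AGM}, Wiley, 1987.

\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. 141 (2008), 519--538.

\bibitem[Cox]{Cox} D. A. Cox, \emph{Primes of the form $x^2+ny^2$}, Wiley, 1989.

\bibitem[DF]{DF} J. Diller and C. Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. 123 (2001), 1135--1169.

\bibitem[FJ]{FJ} C. Favre and M. Jonsson, \emph{Eigenvaluations}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 309--349.

\bibitem[FMR]{FMR} P. C. Fischer, A. R. Meyer and A. L. Rosenberg, \emph{Counter machines and counter languages}, Math. Systems Theory 2 (1968), 265--283.

\bibitem[Ha]{Ha} R. G. Halburd, \emph{Elementary exact calculations of degree growth and entropy for discrete equations}, Proc. R. Soc. A 473 (2017), 20160831.

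\bibitem[HP]{HP} B. Hasselblatt and J. Propp, \emph{Degree-growth of monomial maps}, Ergodic Theory Dynam. Systems 27 (2007), 1375--1397.

\bibitem[HV]{HV} J. Hietarinta and C. Viallet, \emph{Singularity confinement and chaos in discrete systems}, Phys. Rev. Lett. 81 (1998), 325--328.

\bibitem[Hu]{Hu} F. Hu, \emph{Degree growth of rational and meromorphic self-maps}, arXiv:2610.18094.

\bibitem[L]{L} D. A. Lind, \emph{The entropies of topological Markov shifts and a related class of algebraic integers}, Ergodic Theory Dynam. Systems 4 (1984), 283--300.

\bibitem[Pos]{Pos} \emph{Positivity is undecidable for polynomial maps}, arXiv:2612.22225.

\bibitem[RGWMS]{RGWMS} A. Ramani, B. Grammaticos, R. Willox, T. Mase and J. Satsuma, \emph{Calculating the algebraic entropy of mappings with unconfined singularities}, arXiv:1711.09237.

\bibitem[T]{T} T. Takenawa, \emph{Degree growth, orbit graphs, and functoriality for birational dynamical systems}, arXiv:2606.29274.

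\end{thebibliography}

\end{document}
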